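\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\Btr}{B_{\mathrm{tr}}}
\newcommand{\Bop}{B_{\mathrm{op}}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ima}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
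\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Bethe--Sommerfeld for Rough Potentials]
{Birman--Schwinger Bounds at the Fermi Surface and the Bethe--Sommerfeld Conjecture for Rough Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of $-\Delta+V$ on $L^2(\bbR^\nu)$, $\nu\geq2$, contains a half-line for every real periodic $V\in L^{\nu/2}_{\mathrm{loc}}$ ($L^p_{\mathrm{loc}}$ with $p>1$ if $\nu=2$), provided that $\nu\leq5$ or that the period lattice is rational. For bounded $V$ and arbitrary lattices we also obtain $\nu=6$, and in higher dimensions we show that a gap at energy $\lambda$ has length $o(\lambda^{-3/4})$. No smoothness is assumed. The basic tool is a form of the Birman--Schwinger bound in gaps that applies to Floquet fibers at high energy.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Our subject is the high energy spectrum of
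\[
H=-\Delta+V\quad\text{on }L^2(\bbR^\nu),\qquad \nu\geq2,
\]
where $V$ is real and periodic with respect to a lattice $\Gamma$. The Bethe--Sommerfeld conjecture asserts that $\sigma(H)$ has only finitely many gaps, or equivalently, that it contains a half-line. We call $\Gamma$ \emph{rational} if, after a rescaling, all scalar products of its vectors are rational.

The conjecture was proven for $\nu=2$ by Popov--Skriganov \cite{PoS} and Dahlberg--Trubowitz \cite{DT}, for rational lattices and for $\nu=3$ by Skriganov \cite{Sk1,Sk2}, and for $\nu=4$ by Helffer--Mohamed \cite{HM}; see also Parnovski--Sobolev \cite{PS1,PS2}. Parnovski \cite{Par} proved it for smooth $V$, for all lattices and all $\nu$. Veliev \cite{Vel} has another approach, which needs a number of derivatives growing exponentially with $\nu$.

Much less is known for rough $V$. The lattice point argument of \cite{DT} allows any bounded $V$ when $\nu=2$, and Karpeshina \cite{Kar} treats classes of singular potentials, Coulomb singularities among them, for $\nu=2,3$. But the natural hypothesis is
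\begin{equation}\label{1.1}
V\in L^{\nu/2}_{\mathrm{loc}}\quad(\nu\geq3),\qquad V\in L^p_{\mathrm{loc}}\text{ for some }p>1\quad(\nu=2).
\end{equation}
This is the weakest $L^p$ condition that guarantees that $H$ is a semibounded form sum. Absolute continuity of the spectrum is known under it (see Shen \cite{Shen}). Our first result is:

\begin{theorem}\label{T1.1}
Let $V$ be real and $\Gamma$-periodic and obey \eqref{1.1}. Suppose that $2\leq\nu\leq5$, or that $\nu\geq2$ and $\Gamma$ is rational. Then $\sigma(H)$ contains a half-line.
\end{theorem}

In particular, this settles the conjecture for $\bbZ^\nu$-periodic potentials in the class \eqref{1.1} in every dimension. For general lattices in higher dimensions, we have:

\begin{theorem}\label{T1.2}
Let $\Gamma$ be any lattice and let $V\in L^\infty$ be real and $\Gamma$-periodic. If $\nu=6$, then $\sigma(H)$ contains a half-line. If $\nu\geq7$, a gap with lower endpoint $\lambda$ has length $o(\lambda^{-3/4})$ as $\lambda\to\infty$.
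\end{theorem}

\begin{remarks}
1. We know of no earlier result that covers all of $L^{\nu/2}_{\mathrm{loc}}$ in any dimension $\nu\geq3$, nor of one that treats a general lattice in dimension $\nu\geq5$ without many derivatives on $V$.

2. For lattices that are not rational, we do not decide the conjecture for unbounded $V$ when $\nu=6$, or for bounded $V$ when $\nu\geq7$.
\end{remarks}

The proofs for smooth potentials rest on an analysis of resonant Bloch eigenvalues, which is hard to imagine when all Fourier modes of $V$ matter. We will only count eigenvalues, and for this we take our cue from the work of Frank and Simon \cite{FS} on Lieb--Thirring bounds in gaps. Their key inequality, which also appears in Pushnitski \cite{Push}, bounds the number of eigenvalues that a perturbation of indefinite sign creates in a gap of $A$ by Birman--Schwinger operators containing only the resolvent of $A$. Ky Fan's inequality then lets them estimate the various pieces separately, each in a suitable trace ideal. We need a version in which $A$ has no useful gap, and one pays for making one.

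Write $N(A<E)$ for the number of eigenvalues of $A$ below $E$, and similarly for other conditions. Let $\calI_1,\calI_2$ be the trace and Hilbert--Schmidt classes, with norms $\norm{\cdot}_1,\norm{\cdot}_2$.

\begin{theorem}\label{T1.3}
Let $A$ be semibounded with compact resolvent, let $\delta>0$, and put $W=\abs{A}+\delta$. Let $B_0,B_1,B_2$ be symmetric forms on $Q(A)$ with $\pm B_0\leq\frac14W$ and $K_j=W^{-1/2}B_jW^{-1/2}\in\calI_j$ for $j=1,2$. Then, with $n=8\norm{K_1}_1+64\norm{K_2}_2^2$,
\begin{equation}\label{1.2}
N(A<-\delta)-n\leq N(A+B_0+B_1+B_2<0)\leq N(A<\delta)+n.
\end{equation}
\end{theorem}

This is elementary. Its value here is that, on a Floquet fiber, $\norm{K_2}_2$ sees only the moduli of the Fourier coefficients of $V$.

As in \cite{DT,Sk1,PS1}, we show that the number of Bloch eigenvalues below $\lambda=\rho^2$ cannot be independent of the quasimomentum. For $V=0$, it fluctuates by about $\rho^{(\nu-1)/2}$. Theorem~\ref{T1.3} shows that $V$ changes it on average by at most about $\rho^{\nu-3}$, which is enough for $\nu\leq4$. That error comes from scattering through small angles. To do better, we cut momentum space into cones and put the scattering inside each cone into $A$. The resulting operator is controlled by using complex quasimomenta, as in Thomas \cite{Tho}, and spectral averaging, as in Kotani--Simon \cite{KoS}.

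Section~\ref{s2} proves Theorem~\ref{T1.3} and a geometric lemma. Section~\ref{s3} treats $\nu\leq4$, and Section~\ref{s4} rational lattices. Section~\ref{s5} reduces the remaining assertions to one estimate and constructs the cones. That estimate is proven in Sections~\ref{s6}--\ref{s8}. An appendix recalls the proof of a lattice point bound.

\section{Two Counting Lemmas}\label{s2}

We say that an inequality between forms holds \emph{off codimension $n$} if it holds on a subspace of the form domain of codimension at most $n$.

\begin{lemma}\label{L2.1}
{\rm(a)} If $A\leq A'$ off codimension $n$, then $N(A'<0)\leq N(A<0)+n$.

{\rm(b)} Let $W\geq\delta>0$, let $K=W^{-1/2}BW^{-1/2}\in\calI_p$ be selfadjoint, and let $a>0$. Then $\pm B\leq aW$ off codimension $a^{-p}\norm{K}_p^p$.
\end{lemma}

\begin{proof}
For (a), intersect a subspace on which $A'$ is negative with the subspace on which $A\leq A'$. For (b), require $W^{1/2}u$ to be orthogonal to the eigenvectors of $K$ whose eigenvalues exceed $a$ in modulus.
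\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
By (b) with $a=\frac18$, we have $\pm(B_0+B_1+B_2)\leq\frac12W$ off codimension $n$. Now use (a) and $N(A\mp\frac12W<0)=N(A<\pm\delta)$.
\end{proof}

\begin{remark}
Theorem~1.4 of \cite{FS} allows any splitting $B=B_+-B_-$ with $B_\pm\geq0$. The argument above corresponds to the choice $B_\pm=W^{1/2}K_\pm W^{1/2}$. Weights of the form $\abs{-\Delta-\lambda}$ are also central in \cite{FLLS}.
\end{remark}

The second lemma measures the intersection of two spherical shells. We write $\hat p=p/\abs{p}$.

\begin{lemma}\label{L2.2}
Let $\nu\geq3$, $q\neq0$, and $\Omega\subset\{p\in\bbR^\nu:\abs{p}\leq3\rho\}$. Then, for $g_1,g_2\geq0$,
\[
\int_\Omega g_1(\abs{p}^2)\,g_2(\abs{p+q}^2)\,dp\leq C_\nu\,\omega\,\norm{g_1}_{L^1}\norm{g_2}_{L^1},
\]
where one may take
\begin{itemize}
\item[(a)] $\omega=\rho^{\nu-3}/\abs{q}$ always;
\item[(b)] $\omega=\rho^{\nu-4}\theta^{\nu-3}$ if $\theta\leq\frac16$ and, for $p\in\Omega$ and $p'=p+q$, one has $\abs{p},\abs{p'}\in[\rho/3,3\rho]$ and $\abs{\hat p+\hat p'}\leq6\theta$;
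\item[(c)] $\omega=\rho^{\nu-4}/\sin\angle(q,\xi)$ if $\nu\geq4$, $\xi$ is a unit vector, and $\abs{\xi\cdot p}\leq\abs{q}$ on $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $p=t\hat q+\varrho\vartheta$, where $\varrho>0$ and $\vartheta$ is in the unit sphere $S^{\nu-2}$ of $q^\perp$. The numbers $a=\abs{p}^2$ and $b=\abs{p+q}^2$ determine $t$ and $\varrho$, and
\[
dp=\frac{\varrho^{\nu-3}}{4\abs{q}}\,da\,db\,d\vartheta.
\]
This gives (a). In case (b), $\abs{q}\geq\rho/3$ and $\varrho\abs{q}=\abs{p\wedge p'}\leq54\rho^2\theta$, so $\varrho\leq C\rho\theta$. In case (c), for fixed $a,b$, one Cartesian coordinate of $\vartheta$ is confined to an interval of length $2\abs{q}/(\varrho\sin\angle(q,\xi))$. Such a coordinate has bounded density on $S^{\nu-2}$ when $\nu\geq4$.
\end{proof}

\section{Dimensions Two, Three, and Four}\label{s3}

Let $\Gamma^*=\{m:m\cdot\gamma\in2\pi\bbZ\text{ for all }\gamma\in\Gamma\}$ and let $\calB$ be a fundamental parallelepiped of $\Gamma^*$. Norms and Fourier coefficients of potentials refer to normalized measure on $\bbR^\nu/\Gamma$. Adding a constant, we suppose $\widehat V(0)=0$.

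By Sobolev's inequality, \eqref{1.1} makes $\abs{V}$ form bounded with relative bound zero. The operator $H$ is the direct integral of the operators $H(k)=H_0(k)+V$ on $\ell^2(\Gamma^*)$ with matrices
\[
\abs{m+k}^2\delta_{mm'}+\widehat V(m-m').
\]
Their eigenvalues are continuous in $k$ and sweep out $\sigma(H)$ (see \cite[Sect.~XIII.16]{RS4} and \cite{Shen}). So the $\Gamma^*$-periodic function $N_V(\lambda,k)=N(H(k)<\lambda)$ obeys
\begin{equation}\label{3.1}
\lambda\notin\sigma(H)\ \Longrightarrow\ N_V(\lambda,\cdot)\text{ is constant}.
\end{equation}
The free function $N_0(\lambda,k)$ counts lattice points in a ball. We need the following result of Parnovski--Sobolev \cite{PS1}, whose short proof is in the appendix.

\begin{proposition}\label{P3.1}
Let $D$ be $N_0(\rho^2,\cdot)$ minus its mean over $\calB$. For each $\varepsilon>0$ and all large $\rho$,
\[
\int_\calB\abs{D(k)}\,dk\geq\rho^{(\nu-1)/2-\varepsilon}.
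\]
\end{proposition}

From now on, $\rho$ is large, $\lambda\in[\rho^2,2\rho^2]$, and $\dist(k,\calB)\leq1$. Constants may depend on $\nu$, $\Gamma$, and $V$. \emph{We write $a\lesssim b$ for $a\leq C(\log\rho)^Cb$.} Put
\[
X=H_0(k)-\lambda,\qquad X_m=\abs{m+k}^2-\lambda,\qquad W_0=\abs{X}+\rho^{-1}.
\]
Let $\calA=\{m\in\Gamma^*:\rho/2\leq\abs{m}\leq2\rho\}$, let $P$ be the projection onto $\ell^2(\calA)$, and let $P^\perp=1-P$. For large $\rho$,
\begin{equation}\label{3.2}
\abs{X}P^\perp\geq c(H_0(k)+\rho^2)P^\perp,\quad\text{and so}\quad P^\perp\abs{V}P^\perp\leq\tfrac18\abs{X}P^\perp.
\end{equation}
We often use the following two facts, valid for $g\geq0$:
\begin{equation}\label{3.3}
\int_{\calB+\kappa}\sum_mg(m+k)\,dk=\int_{\bbR^\nu}g,\qquad \int_{\abs{p}\leq3\rho}g(\abs{p}^2)\,dp\leq C\rho^{\nu-2}\norm{g}_{L^1}.
\end{equation}

\begin{lemma}\label{L3.2}
Let $\nu\geq3$, $\abs{\kappa}\leq1$, and let $v\in L^{\nu/2}(\bbR^\nu/\Gamma)$ be real with mean zero. Then, with constants independent of $v$,
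\[
\int_{\calB+\kappa}\norm{W_0^{-1/2}(v-P^\perp vP^\perp)W_0^{-1/2}}_2^2\,dk\lesssim\rho^{\nu-3}\sum_{q\neq0}\frac{\abs{\widehat v(q)}^2}{\abs{q}}.
\]
\end{lemma}

\begin{proof}
The integrand is at most
\begin{equation}\label{3.4}
2\sum_{q\neq0}\abs{\widehat v(q)}^2\sum_{m\in\calA}(\abs{X_m}+\rho^{-1})^{-1}(\abs{X_{m+q}}+\rho^{-1})^{-1}.
\end{equation}
For $m\in\calA$, the number $X_{m+q}$ lies in an interval $I_q$ with
\begin{equation}\label{3.5}
\int_{I_q}(\abs{x}+\rho^{-1})^{-1}\,dx\leq C\log\rho.
\end{equation}
Indeed, for $\abs{q}\leq10\rho$, including $q=0$, take $I_q=[-C\rho^2,C\rho^2]$. For larger $q$, one can take $I_q$ of length $12\rho\abs{q}$ and at distance at least $c\abs{q}^2$ from $0$. Now use \eqref{3.3} and Lemma~\ref{L2.2}(a).
\end{proof}

\begin{theorem}\label{T3.3}
Under \eqref{1.1},
\[
\int_\calB\abs{N_V(\lambda,k)-N_0(\lambda,k)}\,dk\lesssim\begin{cases}1&\text{if }\nu=2,\\ \rho^{\nu-3}&\text{if }\nu\geq3.\end{cases}
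\]
\end{theorem}

\begin{proof}
We use Theorem~\ref{T1.3} with $A=X$ and $\delta=\rho^{-1}$. By \eqref{3.3}, the integral of $N(\abs{X}\leq\rho^{-1})$ is $O(\rho^{\nu-3})$.

For $\nu\geq3$, take $B_0=P^\perp VP^\perp$, $B_1=0$, and $B_2=V-B_0$, and use \eqref{3.2} and Lemma~\ref{L3.2}. The sum over $q$ is finite since $L^{\nu/2}\subset L^{2\nu/(\nu+1)}\subset H^{-1/2}$ on the torus.

For $\nu=2$, we have $\pm V\leq B_0+B_1$ with $B_0=2P^\perp\abs{V}P^\perp$ and $B_1=2P\abs{V}P$. Apply Theorem~\ref{T1.3} to $\pm(B_0+B_1)$. Here
\[
\norm{K_1}_1=2\norm{V}_{L^1}\sum_{m\in\calA}(\abs{X_m}+\rho^{-1})^{-1},
\]
whose integral is $O(\log\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1} for $\nu\leq4$]
If $\rho^2\notin\sigma(H)$, then by \eqref{3.1} and Theorem~\ref{T3.3}, $D$ is close in $L^1$ to a constant. Since $D$ has mean zero, we get $\int_\calB\abs{D}\lesssim1$ for $\nu=2,3$ and $\int_\calB\abs{D}\lesssim\rho$ for $\nu=4$. For large $\rho$, this contradicts Proposition~\ref{P3.1}.
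\end{proof}

\section{Rational Lattices}\label{s4}

In this section, $\nu\geq5$ and $\Gamma$ is rational. Thus there is $\alpha>0$ with $m\cdot m'\in\alpha\bbZ$ for all $m,m'\in\Gamma^*$. We use two published results.
\begin{itemize}
\item[(i)] (Skriganov--Sobolev \cite{SS}) For such a lattice, there are $\delta_0,c>0$ so that, for all large $\rho$,
\begin{equation}\label{4.1}
\max_kN_0(\rho^2-\delta_0,k)-\min_kN_0(\rho^2+\delta_0,k)\geq c\rho^{\nu-2}.
\end{equation}
\item[(ii)] (Andrews \cite{And}) A convex polytope in $\bbR^n$, $n\geq2$, with vertices in $\bbZ^n$ and volume $v>0$ has at most $C_nv^{(n-1)/(n+1)}$ vertices.
\end{itemize}
Since \eqref{4.1} concerns special $k$, we need a substitute for Lemma~\ref{L2.2} that holds at every $k$.

\begin{lemma}\label{L4.1}
Uniformly in $k$, in $q\in\Gamma^*\setminus\{0\}$, and in intervals $I,I'$ of length one,
\[
\#\{m\in\calA:X_m\in I,\ X_{m+q}\in I'\}\leq C\rho^{\nu-3+2/\nu}.
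\]
\end{lemma}

\begin{proof}
Since $X_{m+q}-X_m-2m\cdot q$ does not depend on $m$, the number $m\cdot q\in\alpha\bbZ$ takes boundedly many values on this set. Let $d_0$ be the length of a shortest nonzero vector of $\Gamma^*$. After subdividing $I$, it suffices to count a set $S\subset\calA$ on which $m\cdot q$ is constant and $X_m$ varies by less than $d_0^2$.

If $m\in S$ were a convex combination $\sum t_im_i$ of other points of $S$, we would have
\[
\sum t_iX_{m_i}-X_m=\sum t_i\abs{m_i-m}^2\geq d_0^2,
\]
which is impossible. So every point of $S$ is a vertex of its convex hull.

The affine hull of $S$ has dimension $n\leq\nu-1$, and we may suppose $n\geq2$. Identify $\Gamma^*$ with $\bbZ^\nu$. Some projection onto $n$ of the coordinates is injective on this affine hull. It maps $S$ onto the vertex set of a lattice polytope of positive volume at most $C\rho^n$. By (ii), $\#S\leq C\rho^{n-2+2/(n+1)}\leq C\rho^{\nu-3+2/\nu}$.
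\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1} for rational $\Gamma$ and $\nu\geq5$]
Let $\lambda=\rho^2$. Apply Theorem~\ref{T1.3} with $A=X$, $\delta=\delta_0$, $B_0=P^\perp VP^\perp$, $B_1=0$, and $B_2=V-B_0$. Then $\norm{K_2}_2^2$ is bounded by \eqref{3.4}, with $v=V$ and with $\delta_0$ in place of $\rho^{-1}$. Split the ranges of $X_m$ and $X_{m+q}$ into unit intervals. By Lemma~\ref{L4.1}, \eqref{3.5}, and $V\in L^2$, we get $\norm{K_2}_2^2\lesssim\rho^{\nu-3+2/\nu}$. So, uniformly in $k$,
\[
N_0(\lambda-\delta_0,k)-o(\rho^{\nu-2})\leq N_V(\lambda,k)\leq N_0(\lambda+\delta_0,k)+o(\rho^{\nu-2}).
\]
By \eqref{4.1}, $N_V(\lambda,\cdot)$ is not constant for large $\lambda$. Now use \eqref{3.1}.
\end{proof}

\section{Cutting Momentum Space into Cones}\label{s5}

For the rest of the paper, $\Gamma$ is arbitrary. We set
\begin{equation}\label{5.1}
\theta=\rho^{-1/(100\nu)},\quad R=\rho^{1/5},\quad r=\frac{\theta^\nu}{8R}=\tfrac18\rho^{-21/100},\quad M=\rho^{1/100},
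\end{equation}
and consider two cases:
\begin{itemize}
\item[(I)] $\nu=5$, $V\in L^{5/2}_{\mathrm{loc}}$, and $\eta=\rho^{-1/600}$;
\item[(II)] $\nu\geq6$, $V\in L^\infty$, and $\eta=\rho^{-1/2}\theta$.
\end{itemize}
Fix a smooth $\psi\geq0$ with integral one, supported in the open unit ball, and let $\psi_r=r^{-\nu}\psi(\cdot/r)$. Our goal is:

\begin{theorem}\label{T5.1}
In either case, for each large $\rho$ there is a set $\calG\subset\calB$ with $\abs{\calB\setminus\calG}\leq C\theta$ so that, for all $\lambda\in[\rho^2,2\rho^2]$,
\begin{equation}\label{5.2}
\int_\calG\bigl|\psi_r*\bigl(N_V(\lambda,\cdot)-N_0(\lambda,\cdot)\bigr)(k_0)\bigr|\,dk_0\lesssim\eta\rho^{\nu-3}.
\end{equation}
\end{theorem}

To apply it, note that the Fourier coefficient of $N_0(\lambda,\cdot)$ at $\gamma\in\Gamma$ is $\abs{\calB}^{-1}\int_0^\lambda\calJ_\gamma(E)\,dE$, where
\[
\calJ_\gamma(E)=\tfrac12E^{(\nu-2)/2}\int_{S^{\nu-1}}e^{-i\sqrt E\,\gamma\cdot\omega}\,d\omega\qquad(E>0).
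\]
We put $\calJ_\gamma(E)=0$ for $E\leq0$. For $\nu\geq5$, $\calJ_\gamma$ is $C^1$ on $\bbR$. Standard Bessel function bounds give, for $E>0$,
\begin{equation}\label{5.3}
\begin{aligned}
\abs{\calJ_\gamma(E)}&\leq CE^{(\nu-2)/2}(1+\sqrt E\abs{\gamma})^{-(\nu-1)/2},\\
\abs{\calJ'_\gamma(E)}&\leq CE^{(\nu-4)/2}(1+\sqrt E\abs{\gamma})^{-(\nu-3)/2}.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1.1} for $\nu=5$ and of Theorem~\ref{T1.2}]
First let $\nu\in\{5,6\}$ and put $b=\rho^{(\nu-1)/2}$. In both cases $\eta\rho^{\nu-3}=b\rho^{-1/600}$. By \eqref{A.1}, $\abs{\widehat D(\gamma)}\leq Cb\abs{\gamma}^{-(\nu+1)/2}$, so Parseval's identity gives
\[
\norm{D}_{L^2(\calB)}\leq Cb,\qquad\norm{D-\psi_r*D}_{L^2(\calB)}\leq Cr^{1/2}b.
\]
In particular, $\int_{\calB\setminus\calG}\abs{D}\leq C\theta^{1/2}b$. Suppose $\rho^2\notin\sigma(H)$. By \eqref{3.1} and \eqref{5.2}, there is a number $c_0$ with $\int_\calG\abs{D-c_0}\lesssim b\rho^{-1/600}$. Since $D$ has mean zero,
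\[
\abs{\calG}\abs{c_0}\leq\int_\calG\abs{D-c_0}+\int_{\calB\setminus\calG}\abs{D}.
\]
Hence $\int_\calB\abs{D}\lesssim b(\rho^{-1/600}+\theta^{1/2})$. For large $\rho$, this contradicts Proposition~\ref{P3.1}.

Now let $\nu\geq7$, and let $[\rho^2,\rho^2+t]$ lie in a gap, with $0<t\leq\rho^2$. Put $g=N_0(\rho^2+t,\cdot)-N_0(\rho^2,\cdot)$. Using \eqref{5.2} at both energies, we get $\int_\calG\psi_r*g\lesssim\eta\rho^{\nu-3}$. The mean of $g$ is at least $ct\rho^{\nu-2}$. By \eqref{5.3}, $\psi_r*g$ differs from this mean by at most $Ct\rho^{\nu-2}\rho^{-(\nu-1)/2}r^{-1/2}=o(t\rho^{\nu-2})$ in $L^2$. Therefore $t\lesssim\eta/\rho=\theta\rho^{-3/2}$, and so $t=o(\rho^{-3/2})$.
\end{proof}

We turn to the construction behind Theorem~\ref{T5.1}. Let $V_1$ be $V1_{\{\abs{V}\leq M/2\}}$ minus its mean, and let $V_2=V-V_1$. Both have mean zero, $\norm{V_1}_{L^\infty}\leq M$, and $\norm{V_1}_{L^2}\leq\norm{V}_{L^2}$. In case (I), $\norm{V_2}_{L^2}^2\leq CM^{-1/2}$. In case (II), $V_2=0$ for large $\rho$. So in both cases
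\begin{equation}\label{5.4}
\norm{V_2}_{L^2}^2\leq C\eta^3.
\end{equation}
We will cut along hyperplanes whose normals lie in $\Gamma$ and avoid the directions in which $\widehat V_1$ is concentrated.

\begin{lemma}\label{L5.2}
There are $\gamma_1,\dots,\gamma_L\in\Gamma$, with $L\leq C\theta^{1-\nu}$ and $0<\abs{\gamma_l}\leq2R$, so that every unit vector is within $3\theta$ of some $\xi_l=\gamma_l/\abs{\gamma_l}$, and for each $l$,
\begin{equation}\label{5.5}
\sum_{q\neq0}\frac{\abs{\widehat V_1(q)}^2}{\sin\angle(q,\gamma_l)+\rho^{-1}}\leq C\theta^{-\nu}(1+\rho R^{1-\nu}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $q\neq0$. For $t\geq1$, at most $CRt^{\nu-1}$ points $\gamma\in\Gamma$ with $\abs{\gamma}\leq2R$ lie within $t$ of the line $\bbR q$. Summing over dyadic $t$,
\[
\sum_{0<\abs{\gamma}\leq2R}(\sin\angle(q,\gamma)+\rho^{-1})^{-1}\leq C(\rho R+R^\nu).
\]
Multiply this by $\abs{\widehat V_1(q)}^2$ and sum over $q$. Let $\omega_1,\dots,\omega_L$ be a $\theta$-net in $S^{\nu-1}$. The ball of radius $\theta R$ about $R\omega_l$ contains at least $c(\theta R)^\nu$ points of $\Gamma$, so one of them obeys \eqref{5.5}. For that point, $\abs{\xi_l-\omega_l}\leq2\theta$.
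\end{proof}

Define
\[
\calG=\{k_0\in\calB:\dist(k_0\cdot\gamma_l,2\pi\bbZ)\geq\theta^\nu\text{ for all }l\}.
\]
Since $k_0\cdot\gamma_l$ is uniformly distributed modulo $2\pi$, we have $\abs{\calB\setminus\calG}\leq CL\theta^\nu\leq C\theta$.

Fix $k_0\in\calG$. Then $\abs{\xi_l\cdot(m+k_0)}\geq4r$ for every $m\in\Gamma^*$ and every $l$. Partition $\calA$ according to the vector of signs $(\sgn\xi_l\cdot(m+k_0))_{l=1}^L$, and call the classes \emph{cones}. Two cones are \emph{opposite} if their sign vectors are negatives of each other. They are \emph{transversal} if they are neither equal nor opposite.

Unit vectors $u,u'$ with the same sign vector obey $\abs{u-u'}\leq6\theta$. Otherwise, the unit vector $n$ in the direction of $u-u'$ would have $n\cdot u=-n\cdot u'>3\theta$, and a $\xi_l$ within $3\theta$ of $n$ would separate $u$ from $u'$. So, for $\abs{k-k_0}\leq3r$, we have:
\begin{itemize}
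\item[(C1)] For $m$ in a given cone, $\xi_l\cdot(m+k)$ has a fixed sign and modulus at least $r$.
\item[(C2)] For each cone $\calK$ there is a unit vector $e_\calK$, independent of $k$, with $e_\calK\cdot(m+k)\geq\rho/4$ for all $m\in\calK$.
\item[(C3)] If $m,m'$ lie in opposite cones, then $p=m+k$ and $p'=m'+k$ obey $\abs{\hat p+\hat p'}\leq6\theta$.
\end{itemize}

Split the matrix $PV_1P$ according to whether its two indices lie in equal, transversal, or opposite cones:
\[
PV_1P=U+\Btr+\Bop.
\]
These Hermitian matrices depend on $k_0$ but not on $k$. Since $U$ and $\Bop$ have at most one nonzero block in each block row and column, their norms are at most $M$. On $\ell^2(\calA)$, put
\begin{equation}\label{5.6}
Y=X+U=\bigoplus_\calK Y_\calK,\qquad\delta=24\eta/\rho,\qquad W=\abs{Y}+\delta.
\end{equation}

For $t=1,2,3$ and a function $g$ of $(k_0,k)$, let
\[
\bbE_t\,g=r^{-\nu}\int_\calG dk_0\int_{\abs{k-k_0}<tr}g\,dk.
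\]
By \eqref{3.3}, $\bbE_t\sum_mg(m+k)\leq C\int g$ for any $g\geq0$ on $\bbR^\nu$. We say that a matrix $Z$ on $\ell^2(\calA)$, depending on $k_0$ only, has \emph{density $h$} if, for all $g_1,g_2\geq0$,
\[
\bbE_3\sum_{m,m'\in\calA}\abs{Z_{mm'}}^2g_1(X_m)g_2(X_{m'})\leq h\norm{g_1}_{L^1}\norm{g_2}_{L^1}.
\]
Only the values of $g_1,g_2$ on $[-C\rho^2,C\rho^2]$ matter here.

\begin{lemma}\label{L5.3}
The matrices $U+\Btr$, $\Bop$, and $\Btr+\Bop$ have densities
\[
C\rho^{\nu-3},\qquad C\eta^2\rho^{\nu-3},\qquad h_*:=C\rho^{\nu-4}\theta^{-2\nu}(1+\rho R^{1-\nu}),
\]
respectively. Moreover,
\begin{equation}\label{5.7}
M^4r^{-2}h_*\leq C\eta\rho^{\nu-3}.
\end{equation}
\end{lemma}

\begin{proof}
Put $p=m+k$ and $q=m'-m$. The first density follows from Lemma~\ref{L2.2}(a). The second follows from (C3) and Lemma~\ref{L2.2}(b), since $\theta^{\nu-3}/\rho\leq\theta^2/\rho\leq\eta^2$.

If $m,m'$ are in different cones, then for some $l$ the numbers $\xi_l\cdot p$ and $\xi_l\cdot(p+q)$ have opposite signs, and so $\abs{\xi_l\cdot p}\leq\abs{q}$. For such $p$, parts (a) and (c) of Lemma~\ref{L2.2} together allow $\omega=C\rho^{\nu-4}(\sin\angle(q,\gamma_l)+\rho^{-1})^{-1}$. Summing over $q$ and $l$ with \eqref{5.5} gives the third density.

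By \eqref{5.1}, the left side of \eqref{5.7} is $C\rho^{\nu-3.52}(1+\rho^{(6-\nu)/5})$. This is $O(\eta\rho^{\nu-3})$ in both cases.
\end{proof}

\section{Complex Quasimomenta}\label{s6}

For fixed $k_0$, the matrix $Y_\calK$ is a polynomial in $k$, and
\begin{equation}\label{6.1}
X_m(k+i\kappa)=X_m(k)-\abs{\kappa}^2+2i\kappa\cdot(m+k).
\end{equation}
By (C1) and (C2), $\Ima Y_\calK(k+i\kappa)$ has a definite sign if $\kappa$ is a nonzero multiple of some $\xi_l$ or of $e_\calK$. The next lemma lets us move an integral in these directions.

\begin{lemma}\label{L6.1}
Let $\xi$ be a unit vector and $\ell>0$. Let $\Psi$ be a smooth, compactly supported matrix function on $\bbR^\nu$, and let $g$ be a matrix function holomorphic near $\operatorname{supp}\Psi+i[0,\ell]\xi$. Then
\[
\Bigl|\int\tr(\Psi g)\,dk\Bigr|\leq C\max_{0\leq j\leq4}\,\sup_{0<y\leq\ell}\Bigl(\frac y\ell\Bigr)^3\ell^j\int\bigl|\tr\bigl(\partial_\xi^j\Psi(k)\,g(k+iy\xi)\bigr)\bigr|\,dk.
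\]
\end{lemma}

\begin{proof}
Let $\Phi(y)=\int\tr(\Psi(k)g(k+iy\xi))\,dk$. By the Cauchy--Riemann equations and integration by parts, $\Phi^{(j)}$ is the same integral with $(-i\partial_\xi)^j\Psi$ in place of $\Psi$. Now use Taylor's formula,
\[
\Phi(0)=\sum_{j=0}^3\frac{(-\ell)^j}{j!}\,\Phi^{(j)}(\ell)+\frac16\int_0^\ell y^3\Phi^{(4)}(y)\,dy.\qedhere
\]
\end{proof}

\begin{lemma}\label{L6.2}
Fix $k_0\in\calG$, a cone $\calK$, a sign $s=\pm1$, and $w>0$. Let $\kappa\in\bbR^\nu$ obey $s\kappa\cdot(m+k)\geq0$ for $m\in\calK$ and $\abs{k-k_0}\leq3r$, and put
\[
G(k)=(Y_\calK(k+i\kappa)+isw)^{-1}.
\]
Let $0<\ell\leq r$, and let $a(k)$ be a smooth matrix function with rows indexed by $\calK$. Suppose $\ell^j\norm{\partial_{e_\calK}^ja(k)}_2\leq\beta(k)$ for $0\leq j\leq4$. Then
\[
\int_{\abs{k-k_0}<2r}\abs{\Ima\tr(a^*Ga)}\,dk\leq\frac C{\rho\ell}\int_{\abs{k-k_0}<3r}\beta(k)^2\,dk.
\]
\end{lemma}

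\begin{proof}
Let $\phi\geq0$ be a cutoff at scale $r$ that equals one on the smaller ball and is supported in the larger. Since $\Ima\tr(a^*Ga)$ has constant sign, the left side is at most $\abs{\int\tr(\Psi G)\,dk}$, where $\Psi=\phi\,aa^*$. We have $\ell^j\norm{\partial_{e_\calK}^j\Psi}_1\leq C\beta^2$. By \eqref{6.1} and (C2), $\norm{G(k+iyse_\calK)}\leq(w+\rho y/2)^{-1}$ for $y\geq0$. Apply Lemma~\ref{L6.1} with $\xi=se_\calK$.
\end{proof}

Since $\norm{Y}\leq C\rho^2$, we have
\begin{equation}\label{6.2}
W^{-1}\leq C\sum_w\frac w{Y^2+w^2},\qquad\frac w{Y^2+w^2}=-\Ima(Y+iw)^{-1},
\end{equation}
where $w$ runs over the $O(\log\rho)$ numbers $2^n\delta\leq C\rho^2$, $n\geq0$.

\begin{corollary}\label{C6.3}
{\rm(a)} Let $\rho^{-1}\leq\mu\leq2\rho^{2/3}$. Let $\chi$ be smooth and supported in $[-2\mu,2\mu]$, with $\abs{\chi^{(j)}}\leq C\mu^{-j}$ for $0\leq j\leq4$. If $Z$ has density $h$ and $a=\chi(X)Z(X^2+\mu^2)^{-1/4}$, then
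\[
\bbE_1\tr(a^*W^{-1}a)\lesssim h.
\]
{\rm(b)} $\bbE_1N(\abs{Y}\leq\delta)\leq C\eta\rho^{\nu-3}$.
\end{corollary}

\begin{proof}
(a) Take $\ell=\mu/\rho\leq r$. For $m\in\calA$, a unit vector $e$, and $j\geq1$, we have $\ell^j\abs{\partial_e^jX_m}\leq C\mu$. So, for $j\leq4$,
\[
\ell^j\abs{\partial_e^ja_{mm'}}\leq C\,1_{\{\abs{X_m}\leq2\mu\}}\abs{Z_{mm'}}(X_{m'}^2+\mu^2)^{-1/4}.
\]
The sum of the squares of the right sides has $\bbE_3$-average $\lesssim h\mu$. Use \eqref{6.2}, apply Lemma~\ref{L6.2} with $\kappa=0$ to the rows in each cone, and sum.

(b) Take $\mu=\rho^{2/3}$ and $\chi$ as in (a) with $\chi=1$ on $[-\mu,\mu]$. Let $a=\chi(X)$. A normalized eigenvector $u$ of $Y$ with eigenvalue in $[-\delta,\delta]$ has $\norm{Xu}\leq2M$, and so $\norm{au}\geq\frac12$. Thus
\[
N(\abs{Y}\leq\delta)\leq8\delta\tr\Bigl(a^*\frac\delta{Y^2+\delta^2}\,a\Bigr).
\]
As in (a), the $\bbE_1$-average of this trace is at most $C\mu^{-1}\bbE_3N(\abs{X}\leq2\mu)\leq C\rho^{\nu-2}$.
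\end{proof}

Here is the main estimate of this section. Note that the weight is built from $Y$, not from $X$.

\begin{proposition}\label{P6.4}
$\bbE_1\norm{W^{-1/2}\Btr W^{-1/2}}_2^2\lesssim M^4r^{-2}h_*$.
\end{proposition}

\begin{proof}
Fix $k_0$. Let $\phi\geq0$ be a cutoff at scale $r$ that equals one for $\abs{k-k_0}\leq r$ and is supported in $\abs{k-k_0}<2r$. We bound $\int\phi\tr(W^{-1}\Btr W^{-1}\Btr)\,dk$ by using \eqref{6.2} for both factors $W^{-1}$ and writing each imaginary part as a difference of resolvents. This leads to the integrals
\[
I=\int\phi\tr(GAG'A^*)\,dk,\qquad G=(Y_\calK+isw)^{-1},\quad G'=(Y_{\calK'}+is'w')^{-1}.
\]
Here $\calK,\calK'$ are transversal, $A$ is the corresponding block of $\Btr$, and $s,s'\in\{\pm1\}$. We claim that
\begin{equation}\label{6.3}
\abs{I}\leq\frac{CM^4}{r^2}\int_{\abs{k-k_0}<3r}\tau\,dk,\qquad\tau(k)=\sum_{m,m'}\frac{\abs{A_{mm'}}^2}{(\abs{X_m}+1)(\abs{X_{m'}}+1)}.
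\end{equation}
Given this, we sum over $\calK,\calK',s,s',w,w'$, integrate over $k_0$, and use Lemma~\ref{L5.3} to finish the proof.

The sign vectors of transversal cones agree in some place and differ in another. So by (C1), whatever $s$ and $s'$ are, there is a $\xi\in\{\pm\xi_l\}$ with
\[
s\,\xi\cdot(m+k)\geq r\quad(m\in\calK),\qquad s'\xi\cdot(m'+k)\geq r\quad(m'\in\calK').
\]
In what follows, all matrices are evaluated at $k+iy\xi$ with $0<y\leq r$, while $\tau$ is evaluated at $k$. By \eqref{6.1}, $s\Ima G^{-1}\geq2yr$. So for any matrix $z$,
\begin{equation}\label{6.4}
2yr\norm{Gz}_2^2\leq\abs{\Ima\tr(z^*Gz)}.
\end{equation}

On $\ell^2(\calK)$, define the diagonal matrix $S=(X+is(w+1))^{-1/2}$, using the principal branch. Its entries obey
\begin{equation}\label{6.5}
\abs{S_m}\leq1,\qquad\abs{S_m}^2\leq\frac C{\abs{X_m(k)}+1},\qquad\abs{\partial_e^jS_m}\leq C\rho^j\abs{S_m}
\end{equation}
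for unit vectors $e$ and $j\leq4$. The matrix $\Lambda=G^{-1}-S^{-2}$ is the block of $U-is$ on $\calK$. It is independent of $k$ and has norm at most $2M$. Two uses of the resolvent identity give
\[
G=SOS,\qquad O=1-S\Lambda S+S\Lambda G\Lambda S.
\]
Define $S',O'$ similarly on $\calK'$, and put $a=SAS'$ and $b=S'A^*S$. Then
\[
\abs{\tr(GAG'A^*)}=\abs{\tr(OaO'b)}\leq\norm{Oa}_2^2+\norm{O'b}_2^2.
\]
Moreover, $\norm{Oa}_2\leq CM(\norm{a}_2+\norm{G\Lambda a}_2)$ and $\norm{a}_2^2\leq C\tau$.

By \eqref{6.5}, Lemma~\ref{L6.2} applies to the matrix $\Lambda a$, with $\kappa=y\xi$, $\ell=1/\rho$, and $\beta^2=CM^2\tau$. Together with \eqref{6.4}, it gives
\[
\int_{\abs{k-k_0}<2r}\norm{Oa}_2^2\,dk\leq\frac{CM^4}{yr}\int_{\abs{k-k_0}<3r}\tau\,dk.
\]
The same bound holds for $O'b$. Now Lemma~\ref{L6.1}, with $\Psi=\phi$ and $\ell=r$, yields \eqref{6.3}.
\end{proof}

\section{Decoupling the Cones}\label{s7}

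For opposite cones and $s=s'$, there is no direction $\xi$ as in the last proof. So we treat $\Bop$ differently. We use a congruence to gain a term $\eta W_0$ and let this term absorb most of $\Bop$.

Let $n_0=\#\{m\in\Gamma^*:\abs{m}<\rho/2\}$.

\begin{proposition}\label{P7.1}
$\bbE_1\abs{N_V(\lambda,k)-n_0-N(Y<0)}\lesssim\eta\rho^{\nu-3}$.
\end{proposition}

We need two lemmas. In both, $\widetilde Y=Y+\Btr+\Bop$, acting on $\ell^2(\calA)$.

\begin{lemma}\label{L7.2}
There is an $n_1(k)$ with $\bbE_1n_1\lesssim\eta\rho^{\nu-3}$ and
\[
N(\widetilde Y+\tfrac\eta2W_0<0)-n_1\leq N_V(\lambda,k)-n_0\leq N(\widetilde Y-\tfrac\eta2W_0<0)+n_1.
\]
\end{lemma}

\begin{proof}
We have $H(k)-\lambda=(\widetilde Y\oplus XP^\perp)+B$, where
\[
B=(PV_1P^\perp+P^\perp V_1P)+P^\perp VP^\perp+(V_2-P^\perp V_2P^\perp).
\]
We bound each term, together with its negative. By \eqref{3.2} and the Schwarz inequality, the first is bounded by $\frac18\abs{X}P^\perp+CM^2\rho^{-2}P$, and the second by $\frac18\abs{X}P^\perp$. By Lemma~\ref{L2.1}(b), the third is bounded by $\frac\eta4W_0$ off codimension
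\[
n_1=16\eta^{-2}\norm{W_0^{-1/2}(V_2-P^\perp V_2P^\perp)W_0^{-1/2}}_2^2.
\]
Lemma~\ref{L3.2} and \eqref{5.4} give the bound on $\bbE_1n_1$.

Since $M^2/\rho=o(\eta)$, we obtain $\pm B\leq\frac\eta2W_0P+\frac12\abs{X}P^\perp$ off codimension $n_1$. Each of the operators $(X\pm\frac12\abs{X})P^\perp$ has exactly $n_0$ negative eigenvalues. Now use Lemma~\ref{L2.1}(a).
\end{proof}

\begin{lemma}\label{L7.3}
On $\ell^2(\calA)$, there are positive definite diagonal matrices $T_\pm$ and a matrix $F\geq0$ so that
\begin{align}
T_+(\widetilde Y-\tfrac\eta2W_0)T_+&\geq Y+\Btr-F-\tfrac\delta4,\label{7.1}\\
T_-(\widetilde Y+\tfrac\eta2W_0)T_-&\leq Y+\Btr+F+\tfrac\delta4,\label{7.2}
\end{align}
and $\bbE_1\tr(W^{-1}F)\lesssim\eta\rho^{\nu-3}$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to one on $[-1,1]$, and supported in $[-2,2]$. Let $\mu_j=2^{\abs{j}}/\rho$, and choose $J>0$ with $\rho^{2/3}\leq\mu_J<2\rho^{2/3}$. Thus $J=O(\log\rho)$. Define a smooth partition of unity $\{\chi_j\}_{\abs{j}\leq J}$ on $\bbR$ by $\chi_0(x)=\chi(\rho x)$ and
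\begin{align*}
\chi_{\pm j}(x)&=1_{\{\pm x>0\}}\bigl(\chi(x/\mu_j)-\chi(x/\mu_{j-1})\bigr)\qquad(0<j<J),\\
\chi_{\pm J}(x)&=1_{\{\pm x>0\}}\bigl(1-\chi(x/\mu_{J-1})\bigr).
\end{align*}
For $j\neq0$, we have $\abs{x}\geq\mu_j/2$ on the support of $\chi_j$. We write $\chi_j$ also for $\chi_j(X)$. Put
\[
t_j^\pm=1\pm\eta\sgn j,\qquad T_\pm=\sum_jt_j^\pm\chi_j=1\pm\eta\sgn(X)(1-\chi_0).
\]
Since $(1-\chi_0)\abs{X}\geq W_0-3/\rho$ and $\eta$ is small, we have $\pm(T_\pm^2-1)X\geq\frac74\eta(W_0-3/\rho)$ and $T_\pm^2\leq\frac32$. Recalling that $\delta/4=6\eta/\rho$, we get
\begin{equation}\label{7.3}
\pm\bigl[T_\pm(X\mp\tfrac\eta2W_0)T_\pm-X\bigr]\geq\eta W_0-\tfrac\delta4.
\end{equation}

Next, let $Z_1=\eta(U+\Btr)$ and $Z_2=\Bop$. Both are Hermitian, have norm at most $M$, and by Lemma~\ref{L5.3} have density $C\eta^2\rho^{\nu-3}$. We have
\[
T_\pm(U+\Btr+\Bop)T_\pm=U+\Btr+Z^\pm,
\]
where
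\[
Z^\pm=\sum_{i,j}\chi_i\Bigl(\frac{t_i^\pm t_j^\pm-1}\eta\,Z_1+t_i^\pm t_j^\pm Z_2\Bigr)\chi_j.
\]
The coefficients of $Z_1$ and $Z_2$ are at most $3$ in modulus. By \eqref{7.3}, the bounds \eqref{7.1} and \eqref{7.2} will follow from
\begin{equation}\label{7.4}
\abs{\langle u,Z^\pm u\rangle}\leq\eta\langle u,W_0u\rangle+\langle u,Fu\rangle.
\end{equation}

The terms with $\abs{i}=\abs{j}=J$ contribute at most $CM\mu_J^{-1}\langle u,W_0u\rangle$. This is at most $\frac\eta2\langle u,W_0u\rangle$, since $M\rho^{-2/3}=o(\eta)$.

For the other terms, by symmetry we may suppose $\abs{j}\leq\abs{i}$ and $\abs{j}<J$. On the range of $\chi_i$, we then have $(X^2+\mu_j^2)^{1/2}\leq3W_0$. So, with
\[
a_{j,n}=\chi_jZ_n(X^2+\mu_j^2)^{-1/4}\qquad(n=1,2),
\]
the Schwarz inequality gives
\[
\abs{\langle\chi_iu,Z_n\chi_ju\rangle}\leq\sqrt3\,\langle u,W_0u\rangle^{1/2}\norm{a_{j,n}^*u}.
\]
Summing over $i,j,n$, we obtain \eqref{7.4} with
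\[
F=C\eta^{-1}J^3\sum_{\abs{j}<J}\sum_{n=1}^2a_{j,n}a_{j,n}^*.
\]
By Corollary~\ref{C6.3}(a), $\bbE_1\tr(W^{-1}F)\lesssim\eta^{-1}\eta^2\rho^{\nu-3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P7.1}]
A congruence preserves the number of negative eigenvalues. Apply Theorem~\ref{T1.3} to the right sides of \eqref{7.1} and \eqref{7.2}, with $A=Y$, $B_0=\mp\delta/4$, $B_1=\mp F$, and $B_2=\Btr$. With Lemma~\ref{L7.2}, this gives
\begin{multline*}
\abs{N_V(\lambda,k)-n_0-N(Y<0)}\\
\leq n_1+N(\abs{Y}\leq\delta)+8\tr(W^{-1}F)+64\norm{W^{-1/2}\Btr W^{-1/2}}_2^2.
\end{multline*}
The averages of the four terms are controlled, in order, by Lemma~\ref{L7.2}, Corollary~\ref{C6.3}(b), Lemma~\ref{L7.3}, and Proposition~\ref{P6.4} together with \eqref{5.7}.
\end{proof}

\section{The Decoupled Operator}\label{s8}

It remains to compare $Y$ with $X$, both acting on $\ell^2(\calA)$. Here we use the cancellation provided by the convolution in \eqref{5.2}. For a function $g(k_0,k)$, put
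\[
[g]=\int_\calG\Bigl|\int\psi_r(k_0-k)\,g(k_0,k)\,dk\Bigr|\,dk_0.
\]
This is a seminorm, and $[g]\leq C\,\bbE_1\abs{g}$.

Let $f$ be smooth and nonincreasing, with $f=1$ on $(-\infty,-\delta]$, $f=0$ on $[\delta,\infty)$, $\abs{f'}\leq C/\delta$, and $\abs{f''}\leq C/\delta^2$. Define
\[
\varphi(x,x')=\int_0^1f''((1-t)x+tx')\,dt,\qquad Q=\tfrac12\sum_{m,m'}\abs{U_{mm'}}^2\varphi(X_m,X_{m'}).
\]

\begin{lemma}\label{L8.1}
$[\tr f(Y)-\tr f(X)-Q]\leq CM^3r^{-2}\rho^{\nu-4}$.
\end{lemma}

\begin{proof}
As $\varepsilon\downarrow0$, the Poisson integrals of $f$,
\[
f_\varepsilon(x)=-\frac1\pi\int f'(E)\Ima\log(x-E+i\varepsilon)\,dE,
\]
converge to $f$ uniformly with two derivatives. Also, $\int\abs{f'}=1$. So it suffices to prove the bound with $f(x)$ replaced by $\log(x-E+i\varepsilon)$, uniformly in $\abs{E}\leq\delta$ and $\varepsilon>0$.

Let $G_t=(X+tU-E+i\varepsilon)^{-1}$. For the logarithm, $Q=-\frac12\tr((G_0U)^2)$, and the difference of the traces is $\int_0^1\tr(G_tU)\,dt$. Since $\widehat V_1(0)=0$, we have $\tr(G_0U)=0$. So, by the resolvent identity, the quantity to be estimated is
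\[
\int_0^1t^2\tr(G_tUG_0UG_0U)\,dt.
\]

The trace is a sum over cones. Evaluate the term for $\calK$ at $k+iye_\calK$, where $0<y\leq r$. By \eqref{6.1} and (C2), on this block $\norm{G_t}\leq2/(\rho y)$, and the entries of $G_0$ are bounded by $C(\abs{X_m(k)-E}+\rho y)^{-1}$. So $(y/r)^3$ times the modulus of this term is at most
\[
C\Bigl(\frac yr\Bigr)^3\frac{M^3}{\rho y}\sum_{m\in\calK}\frac1{(\abs{X_m(k)-E}+\rho y)^2}\leq\frac{CM^3}{\rho r}\sum_{m\in\calK}\frac1{(\abs{X_m(k)-E}+\rho r)^2}.
\]
Apply Lemma~\ref{L6.1} with $\Psi=\psi_r(k_0-\cdot)$ and $\ell=r$, sum over $\calK$, and integrate over $k_0$ using \eqref{3.3}. The result is $CM^3\rho^{\nu-2}(\rho r)^{-2}$.
\end{proof}

\begin{lemma}\label{L8.2}
$[Q]\lesssim h_*+r^{-3/2}\rho^{\nu-4}$.
\end{lemma}

\begin{proof}
For $x\neq x'$, we have $\varphi(x,x')=(f'(x)-f'(x'))/(x-x')$. So $\varphi$ vanishes unless $\min(\abs{x},\abs{x'})\leq\delta$, and
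\[
\abs{\varphi(x,x')}\leq C(\abs{x}+\delta)^{-1}(\abs{x'}+\delta)^{-1}.
\]
We compare $Q$ with
\[
\widetilde Q=\tfrac12\sum_q\abs{\widehat V_1(q)}^2\Sigma_q,\qquad\Sigma_q(k)=\sum_{m\in\Gamma^*}\varphi(X_m,X_{m+q}).
\]
Two kinds of pairs $(m,m+q)$ contribute to $\widetilde Q-Q$. Those lying in different cones contribute $\lesssim h_*$ to $\bbE_1\abs{\widetilde Q-Q}$, by Lemma~\ref{L5.3}. In the other pairs, one point is outside $\calA$, so it has $\abs{X}\geq c\rho^2$, and the other has $\abs{X}\leq\delta$. These contribute at most $C\delta^{-1}\rho^{-2}\,\bbE_1N(\abs{X}\leq\delta)\leq C\rho^{\nu-4}$.

To estimate $\Sigma_q$, we use
\[
(1-t)X_m+tX_{m+q}=\abs{m+k+tq}^2-E_t,\qquad E_t=\lambda-t(1-t)\abs{q}^2\leq2\rho^2.
\]
The function $\Sigma_q$ is $\Gamma^*$-periodic, and its Fourier coefficient at $\gamma\in\Gamma$ is
\[
\frac1{\abs{\calB}}\int_0^1e^{it\gamma\cdot q}\int f''(E-E_t)\,\calJ_\gamma(E)\,dE\,dt.
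\]
Integrate by parts in $E$. By \eqref{5.3} and $\nu\geq5$, the coefficient is bounded by
\[
C\sup_{E\leq3\rho^2}\abs{\calJ'_\gamma(E)}\leq C\rho^{\nu-4}(1+\abs{\gamma})^{-(\nu-3)/2}.
\]
By Parseval's identity and the rapid decay of $\widehat\psi$, we get $\norm{\psi_r*\Sigma_q}_{L^2(\calB)}\leq Cr^{-3/2}\rho^{\nu-4}$, uniformly in $q$. Summing over $q$ bounds $[\widetilde Q]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5.1}]
We have $\abs{\tr f(Y)-N(Y<0)}\leq N(\abs{Y}\leq\delta)$, and similarly for $X$. By Corollary~\ref{C6.3}(b) and \eqref{3.3}, both errors have $\bbE_1$-average $O(\eta\rho^{\nu-3})$. The bounds in Lemmas~\ref{L8.1} and \ref{L8.2} are $\lesssim M^4r^{-2}h_*$. So, by \eqref{5.7},
\[
[N(Y<0)-N(X<0)]\lesssim\eta\rho^{\nu-3}.
\]
Since $X$ acts here on $\ell^2(\calA)$, we have $N_0(\lambda,k)=n_0+N(X<0)$. Proposition~\ref{P7.1} now gives \eqref{5.2}.
\end{proof}

\section*{Appendix: Proof of Proposition~\ref{P3.1}}
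\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

The argument is that of Parnovski--Sobolev \cite{PS1}. For $\gamma\in\Gamma\setminus\{0\}$, the Fourier coefficient of $D$ is
\begin{equation}\label{A.1}
\begin{aligned}
\widehat D(\gamma)&=\frac1{\abs{\calB}}\int_{\abs{p}<\rho}e^{-i\gamma\cdot p}\,dp\\
&=c\,\frac{\rho^{(\nu-1)/2}}{\abs{\gamma}^{(\nu+1)/2}}\Bigl[\sin\Bigl(\rho\abs{\gamma}-\frac{(\nu-1)\pi}4\Bigr)+O\Bigl(\frac1{\rho\abs{\gamma}}\Bigr)\Bigr],
\end{aligned}
\end{equation}
with $c>0$. We must find a fairly short $\gamma$ for which the sine is not small.

Fix linearly independent $\gamma',\gamma''\in\Gamma$ and an integer $j\geq2$, and let $g(t)=\abs{t\gamma'+\gamma''}$. For large $t$, there is a convergent expansion
\[
g(t)=c_1t+c_0+c_{-1}t^{-1}+\cdots
\]
with $c_{-1}>0$. So the $j$-th forward difference of $g$ at $n$ is $(d_j+o(1))n^{-j-1}$ with $d_j\neq0$.

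Let $n$ be the integer part of $(\abs{d_j}\rho)^{1/(j+1)}$. Then the $j$-th difference of $\rho g$ at $n$ tends to $1$ in modulus as $\rho\to\infty$. If all of the numbers $\rho g(n+i)-(\nu-1)\pi/4$, $0\leq i\leq j$, were within $2^{-j-1}$ of $\pi\bbZ$, this difference would be within $\frac12$ of $\pi\bbZ$, which is false for large $\rho$.

Hence there is a $\gamma$ with $\abs{\gamma}\leq C_j\rho^{1/(j+1)}$ for which the sine in \eqref{A.1} is at least $2^{-j-2}$ in modulus. For this $\gamma$,
\[
\int_\calB\abs{D}\,dk\geq\abs{\calB}\,\abs{\widehat D(\gamma)}\geq C_j^{-1}\rho^{(\nu-1)/2-(\nu+1)/(2j+2)}.
\]
Taking $j$ large proves the proposition. \qed

\end{document}
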